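# The value sets of decomposable forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an incomplete norm form in any number of variables is determined, up to a rational linear change of variables, by the set of integers it represents. We give an exact criterion for two such forms to have the same value set. We also prove that such a form, of degree $d$ in $n<d$ variables, represents $\asymp X^{n/d}$ integers up to $X$. The results hold for a class of decomposable forms that includes all binary forms of degree at least 3 with nonzero discriminant. For two families in this class we obtain an asymptotic formula.

## 1. Introduction

Let $F\in\mathbb Z[x_1,\dots,x_n]$ be a form of degree $d$. Let $R_F(X)$ count the integers $h\in F(\mathbb Z^n)$ with $0<|h|\le X$. How large is $R_F(X)$, and does the set $F(\mathbb Z^n)$ determine $F$?

### Previous results

For binary forms of degree $d\ge3$ with nonzero discriminant, both questions have been answered. Erdős and Mahler [EM] proved $R_F(X)\asymp X^{2/d}$ for irreducible $F$. Following work of Hooley, Heath-Brown [HB1] showed that almost all values have essentially one representation. Stewart and Xiao [SX] obtained the asymptotic formula. Using [FW], Fouvry and Koymans [FK] reduced equality of value sets to a covering of $\mathbb Z^2$ by lattices (see also [CK]). They showed that at most two $\mathrm{GL}_2(\mathbb Z)$-classes of a given degree share a value set.

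The results of [HB1, SX, FW, FK] rest on the determinant method for the surface $F(x)=G(y)$. In many variables, that method gives comparable bounds only in very large degree, as in Salberger and Wooley [SW].

A form is *decomposable* if, like a binary form, it is a product of linear forms over $\mathbb C$. Schmidt [Sc], Thunder [Th] and Stewart [St] studied the number of *vectors* with $|F(x)|\le X$ for such forms. For Thunder's forms of finite type, his theorem and the divisor bound give $X^{n/d-\varepsilon}\ll R_F(X)\ll X^{n/d}$. For $n\ge3$, I know of no earlier general result giving the exact order of $R_F$ or recovering $F$ from its values.

### New results

The *rank* of a decomposable form is the dimension of the span of its linear factors. Call a decomposable form $F\in\mathbb Z[x_1,\dots,x_n]$ **admissible** if it is squarefree, has rank $n$ and degree $d>n$, and
$$\frac{\operatorname{rank}F_0}{\deg F_0}>\frac nd\quad\text{for every factor }F_0\in\mathbb Q[x]\text{ of }F\text{ with }0<\deg F_0<d.\tag{1}$$
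The following forms are admissible.

- Every incomplete norm form $N_{K/\mathbb Q}(\alpha_1x_1+\dots+\alpha_nx_n)$. Here the $\alpha_i$ are $\mathbb Q$-linearly independent algebraic integers, their ratios generate $K$, and $[K:\mathbb Q]>n$. Forms that are degenerate in Schmidt's sense are allowed.
- Every decomposable form with $d>n\ge2$ whose factors are in *general position*, meaning that any $n$ of them are independent. This includes the binary forms above.

Some condition like (1) is needed, since $x_3F_0(x_1,x_2)$ has value set $\mathbb Z$ whenever $F_0$ represents 1.

Write $\operatorname{Aut}(F)=\{\gamma\in\mathrm{GL}_n(\mathbb Q):F\circ\gamma=F\}$.

**Theorem 1.** *Let $F$ and $G$ be admissible forms of any degrees, in $n$ and $m$ variables. The following are equivalent.*

*(a) $F(\mathbb Z^n)=G(\mathbb Z^m)$.*

*(b) Only $o(R_F(X))$ integers $|h|\le X$ lie in exactly one of these two sets.*

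*(c) We have $m=n$ and $G=F\circ\rho$, where $\rho\in\mathrm{GL}_n(\mathbb Q)$ satisfies*
$$\bigcup_{\gamma\in\operatorname{Aut}(F)}\gamma\rho\,\mathbb Z^n=\bigcup_{\gamma\in\operatorname{Aut}(F)}\gamma\,\mathbb Z^n.$$

Say that a value has *essentially one representation* if its integer representations lie in one $\operatorname{Aut}(F)$-orbit.

**Theorem 2.** *If $F$ is admissible, then $R_F(X)\asymp X^{n/d}$. A positive proportion of the values have essentially one representation.*

**Theorem 3.** *Let $F$ be admissible. Suppose that either*

*(i) $F$ has $n$ linearly independent rational linear factors, or*

*(ii) its factors are in general position and $d\ge(3n)^{4n}$.*

*Then $\operatorname{Aut}(F)$ is finite, almost all values have essentially one representation, and*
$$R_F(X)\sim\omega_F\operatorname{vol}\{x\in\mathbb R^n:|F(x)|\le1\}\,X^{n/d}.$$
*Here $\omega_F$ is the mean over $\mathbb Z^n$ of $1/\nu(x)$, where $\nu(x)=\#\{\gamma\in\operatorname{Aut}(F):\gamma x\in\mathbb Z^n\}$ is periodic.*

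**Corollary 4.** *If $F$ is admissible and $\operatorname{Aut}(F)$ is finite, the admissible forms with the same value set fall into finitely many $\mathrm{GL}_n(\mathbb Z)$-classes. If $\operatorname{Aut}(F)\subseteq\{\pm1\}$, there is only one class.*

**Corollary 5.** *Let $M\subset K$ and $M'\subset K'$ be nonzero finitely generated additive subgroups of number fields, each field being generated by the ratios of elements of its subgroup. Suppose that $\operatorname{rank}M<[K:\mathbb Q]$ and $N_{K/\mathbb Q}(M)=N_{K'/\mathbb Q}(M')$. Then $\mathbb QM'=\lambda\sigma(\mathbb QM)$ for a field isomorphism $\sigma:K\to K'$ and some $\lambda\in K'$ of norm 1. If $K$ is not normal and its only proper subfield is $\mathbb Q$, we may take $M'=\lambda\sigma(M)$.*

By contrast, the norms of all ideals do not determine a number field [Pe]. Section 8 gives infinitely many inequivalent quaternary forms with one value set, so the finiteness hypothesis in Corollary 4 is needed. I do not prove the asymptotic formula for every admissible form.

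### Method

Suppose that $F(x)=G(y)$, that $|x|\le B$, and that the common value has a divisor $q$ slightly smaller than $B^n$. Then $x$ and $y$ lie in a few lattices determined by $q$, and they typically have very small coordinates in those lattices. The polynomials of bounded degree vanishing on all such solutions therefore have a basis of small height. This last observation comes from the proof of [HB1, Theorem 4].

If those polynomials did not determine $y$ algebraically from $x$, up to automorphisms, we would find a short integer vector tangent to a level set of $G$. A divisibility argument shows that this is rare. So $y$ is an algebraic function of $x$. Having many integer values forces this function to be polynomial, and degrees force it to be linear.

Lattices attached to prime divisors of values are a classical tool, used by Greaves and, for decomposable forms, in [Xi]. Section 4 is in the spirit of [Th, St]. The covering criterion is modelled on [FK], the weight $\omega_F$ on [SX], and the proof of case (ii) on [SW].

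## 2. Conventions and quoted results

Implied constants and the positive exponents $C,\delta$ may change from line to line. They may depend on the forms and on fixed parameters such as $\varepsilon,\eta,\theta$. They never depend on $B$, on $X$, or on lattices varying with $B$. The word "bounded" has the same meaning.

We use three standard facts.

- A nonzero polynomial of bounded degree vanishes at a proportion $O(1/U)$ of the integer points of a box with all sides $\gg U$.
- If a constructible subset of affine space belongs to a fixed constructible family and is not Zariski dense, it lies in a hypersurface of bounded degree. Images of constructible families are constructible, by Chevalley's theorem.
- A lattice $\Lambda\subseteq\mathbb Z^n$ of full rank has a *reduced basis* $g_1,\dots,g_n$. The lengths $|g_i|$ are comparable to the successive minima, their product is $\asymp[\mathbb Z^n:\Lambda]$, and $x=\sum u_ig_i$ implies $|u_i|\ll|x|/|g_i|$.

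We also quote the following theorems.

**(A)** (Evertse [Ev, Theorem 1].) Fix a number field $E$ and an integer $t$. If $z_0,\dots,z_t\in\mathcal O_E$ have sum zero and no nonempty proper subsum vanishes, then the height of $(z_0:\dots:z_t)$ is $O(\prod_i|N_{E/\mathbb Q}z_i|^2)$.

**(B)** (Edmonds [Ed].) A finite family of vectors of rank $r$ contains $t$ disjoint bases if every subfamily $I$ omits at least $t(r-\operatorname{rank}I)$ members.

**(C)** ([BHB, Theorem 1]; see also [HB2].) Let $P\in\mathbb Z[t,W]$ be absolutely irreducible of bounded degree, and let $B_1,B_2\ge2$. Let $\Theta$ be the maximum of $B_1^aB_2^b$ over the monomials $t^aW^b$ occurring in $P$. Uniformly in its coefficients, $P$ has
$$O\big(\Theta^\varepsilon\exp(\log B_1\log B_2/\log\Theta)\big)$$
integer zeros with $|t|\le B_1$ and $|W|\le B_2$. The bound extends to irreducible complex polynomials, because a curve not defined over $\mathbb Q$ has $O(1)$ rational points by Bézout's theorem.

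**(D)** Let $Z$ be a geometrically irreducible variety over $\mathbb Q$, of dimension $r\ge1$ and degree $D$, in a fixed affine space. It has $O(B^{r-1+1/D+\varepsilon})$ integer points of size at most $B$ (Pila [Pi]). These points lie on $O(B^{rD^{-1/r}+\varepsilon})$ hypersurfaces of bounded degree, none containing $Z$ (Marmon [Ma], extending [HB1, Theorem 14]). The constants depend on $Z$ only through its degree.

Result (D) is used only for Theorem 3(ii).

## 3. The linear factors

Let $F$ be admissible. Fix a Galois number field $E\subset\mathbb C$ over which the forms under consideration split. Write
$$aF=L_1\cdots L_d,$$
where $a$ is a nonzero integer and the linear forms $L_i\in\mathcal O_E[x]$ are permuted by $\operatorname{Gal}(E/\mathbb Q)$.

A *circuit* is a minimal dependent subfamily of the $L_i$. It satisfies a linear relation that is unique up to scaling. Let $\Sigma_F\subset\mathbb Q^n$ be the set where some nonempty proper subsum of a circuit relation vanishes. It is a finite union of proper subspaces.

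Lying in a common circuit generates an equivalence relation on $[d]=\{1,\dots,d\}$. Its classes $I_1,\dots,I_s$ are the *components*. Their spans form a direct sum. Thus $\mathbb C^n=V_1\oplus\dots\oplus V_s$, and for $i\in I_c$ the value $L_i(x)$ depends only on the projection $x_c=\pi_cx\in V_c$. The projections $\pi_c$ are defined over $E$ and are permuted by the Galois group. A first reading may assume $s=1$.

Let $k$ be the algebra of rational matrices of the form $\lambda=\sum\lambda_c\pi_c$. By Galois descent, $k\otimes E=\bigoplus E\pi_c$. So $k$ is a product of number fields, one for each Galois orbit of components. Put $\mathcal O=k\cap M_n(\mathbb Z)$.

Squares of units of $\mathcal O$ preserve $F$. By Dirichlet's unit theorem, every integer vector with $F(x)\ne0$ can be moved by such a square so that $|x_c|\asymp|x_{c'}|$ for all conjugate components $c,c'$. Fix the implied constants, and call such a vector *reduced*.

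These constructions also apply to the restrictions of the $L_i$ to any rational subspace on which $F\not\equiv0$. The next lemma uses admissibility.

**Lemma 3.1.** *Put $f(I)=\operatorname{rank}(L_i:i\in I)-n|I|/d$. Then $f(I)\ge0$, with equality exactly when $I$ is a union of components. The Galois group permutes the components transitively.*

*Proof.* We have $f(\emptyset)=f([d])=0$. Condition (1) says that $f>0$ on all other Galois-stable sets. Since $f$ is submodular, its minimizers are closed under union and intersection. The largest minimizer is Galois-stable, so the minimum is zero.

The minimal nonempty zeros of $f$ are pairwise disjoint. The union of any Galois orbit of them is a stable zero, so it equals $[d]$. Hence they partition $[d]$, they are permuted transitively, and every zero is a union of them. Their ranks add up to $n$, so each is a union of components. Conversely, the values of $f$ on the components add up to zero, so each component is a zero. ∎

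It follows that $k$ is a field and that every component has $d/s\ge2$ members. A nonzero rational vector has all $x_c\ne0$. Also $F(\lambda x)=N(\lambda)^{d/s}F(x)$ for $\lambda\in k$.

An automorphism that fixes each line $\mathbb CL_i$ has the same eigenvalue on all members of a circuit. It therefore lies in $k$ and has norm $\pm1$. Consequently
$$T=\{\lambda\in k:N(\lambda)=1\}\quad\text{has finite index in }\operatorname{Aut}(F).\tag{2}$$

**Lemma 3.2.** *Uniformly for $h\ne0$, the equation $F(x)=h$ has $O(B^\varepsilon)$ integer solutions with $|x|\le B$. This holds for every decomposable form of rank $n$.*

*Proof.* Each ideal $(L_i(x))$ divides $ah$, so it has $O(B^\varepsilon)$ possibilities. It has $O(\log^C B)$ generators with all conjugates $O(B)$. The numbers $L_i(x)$ determine $x$. ∎

**Lemma 3.3.** *Let $i\ne j$ and $1\le H\le B$. For all but $O(B^{n+\varepsilon}/H)$ integer vectors $|x|\le B$, the ideal $\mathfrak d=(L_i(x),L_j(x))$ contains a positive integer at most $H$.*

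*Proof.* Let $\alpha,\beta$ be the coefficients of the first variable in $L_i,L_j$. After reordering the variables, $\alpha\ne0$. The nonzero form $L=\alpha L_j-\beta L_i$ involves only the other variables. Discard the $O(B^{n-1})$ vectors with $L(x)=0$, and fix those other variables.

Since $\mathfrak d$ divides $L(x)$, it has $O(B^\varepsilon)$ possibilities. If two values of the first variable give the same $\mathfrak d$ and differ by $t$, then $N(\alpha)t\in\mathfrak d$. So an ideal containing no positive integer at most $H$ arises $O(B/H)$ times. ∎

**Lemma 3.4 (short tangent vectors).** *There is $\kappa\in(0,1)$, depending only on $F$, such that all but $O(B^{n-\kappa})$ integer vectors $|x|\le B$ have the following property. If $z\in\mathbb Z^n$, $|z|\le B^{1+\kappa}$ and $\nabla F(x)\cdot z=0$, then $z=\sum\lambda_cx_c$ with $\sum\lambda_c=0$.*

*Proof.* Put $H=B^{2\kappa}$. Discard $O(B^{n+\varepsilon}/H)$ vectors so that $|L_i(x)|\ge B/H$ for all $i$, and so that each ideal $(L_i(x),L_j(x))$ with $i\ne j$ contains a positive integer $t_{ij}\le H$.

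Given $z$, put $\lambda_i=L_i(z)/L_i(x)$. These numbers are permuted by the Galois group, are $O(H^2)$, and have sum zero. Suppose that a prime power $\mathfrak p^r$ divides the denominator of $\lambda_i$. Since the sum is zero, it also divides the denominator of some $\lambda_j$ with $j\ne i$. It then divides $L_i(x)$ and $L_j(x)$, and hence $t_{ij}$.

Thus $\prod t_{ij}$ is a common denominator for the $\lambda_i$. The tuple $(\lambda_i)$ therefore lies in a set of $O(H^C)$ tuples that is independent of $x$. Here $C$ depends only on $F$ and $E$.

Suppose that the tuple is not constant on some circuit, with relation $\sum\beta_iL_i=0$. Evaluating this relation at $z$ gives $\sum\beta_i\lambda_iL_i(x)=0$. By uniqueness of the circuit relation, this is a nontrivial linear condition on $x$. All such conditions exclude $O(H^CB^{n-1})$ vectors, which is acceptable for small $\kappa$.

For the remaining $x$, the tuple is constant on each component. The components have equal size, so the conclusion follows. ∎

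## 4. Large representations are rare

**Proposition 4.1.** *For $X,H\ge1$, the number of integers $0<|h|\le X$ having a reduced representation $F(x)=h$ with $|x|\ge HX^{1/d}$ is*
$$O\big(X^{n/d}(H^{-\delta}+X^{-\delta})\big).$$
*In particular, $R_F(X)\ll X^{n/d}$.*

*Proof.* **A polynomial bound.** Let $x\notin\Sigma_F$ be reduced. Applying (A) to each circuit gives $|L_i(x)|\ll|F(x)|^C|L_j(x)|$ for $i,j$ in the same component. Since $x$ is reduced, this also holds for $i,j$ in conjugate components. The product of the $L_j(x)$ over a Galois orbit of components is an integer dividing $aF(x)$. Hence $|x|\ll|F(x)|^C$.

This argument does not use admissibility, so it applies on rational subspaces. By induction on dimension, every nonzero value $h$ taken on $\Sigma_F\cap\mathbb Z^n$ is taken there at a point of size $O(|h|^C)$. Only finitely many subspaces occur in the induction.

Put $B=X^{1/d}$. It now suffices to count the integer vectors with $0<|F(x)|\le X$ and $|x|\ll X^C$ that are of one of two types: those in $\Sigma_F$, and reduced vectors with $|x|\ge HB$.

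**Dyadic classes.** Let $t\ge0$ be the least integer with $|x|\le2^tB$, so $t\ll\log2X$. Let $A_i$ be the least number $2^jB\ge|L_i(x)|$ with $j\ge-dt$ an integer. For each $t$ there are $O((t+1)^d)$ tuples $(A_i)$. We have
$$\prod_{i=1}^dA_i\ll X,\qquad\prod_{i\in J}A_i\ge1\quad\text{for every Galois orbit }J.\tag{3}$$
For the first bound, either all $A_i\le2|L_i(x)|$, or one equals $2^{-dt}B$ and the others are $O(2^tB)$. The second holds because $\prod_{i\in J}L_i(x)$ is a nonzero integer.

Group the vectors by type, by $t$ and by $(A_i)$. Group those of the first type also by a subspace of $\Sigma_F$ containing them. Let $\mathcal C$ be a nonempty class, $S$ its rational span, and $r=\dim S$. Use coordinates given by a basis of $S\cap\mathbb Z^n$.

Choose $r$ points of $\mathcal C$ whose determinant has the largest absolute value $\Delta$. By Cramer's rule, every point of $\mathcal C$ is a combination of them with coefficients in $[-1,1]$. So $\#\mathcal C\le3^r\Delta$. If $(L_i|_S)_{i\in b}$ is a basis of linear forms on $S$, with determinant $\Delta_b\in\mathcal O_E\setminus\{0\}$, it follows that
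$$\#\mathcal C\ll|\Delta_b|^{-1}\prod_{i\in b}A_i.\tag{4}$$

**The case $r<n$.** Put $\mu=(nd-1)/d^2<n/d$. We claim that, for all $I\subseteq[d]$,
$$\operatorname{rank}(L_i|_S:i\in I)+\mu(d-|I|)\ge r.$$
The left side is submodular and Galois-invariant, so it suffices to check Galois-stable $I$. The case $I=[d]$ is clear. Otherwise the integer $r-\operatorname{rank}(L_i|_S:i\in I)$ is strictly less than $n(d-|I|)/d$. This follows from $r<n$ if $I$ is empty, and from (1) if it is not. The gap is at least $1/d$, which proves the claim.

Apply (B) to $nd-1$ copies of each $L_i|_S$. We obtain $d^2$ bases $b$, in which each index occurs at most $nd-1$ times in total. Take the geometric mean of (4) over all Galois translates of these bases. The product of the determinants is a nonzero integer. Thus $\#\mathcal C\ll\prod A_i^{z_i}$, where the exponents $z_i\le\mu$ are constant on Galois orbits. By (3), $\#\mathcal C\ll X^\mu$.

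**The case $r=n$.** The class is of the second type, so $2^t\ge H$ and $|x|\asymp2^tB$. Choose $b$ greedily in order of increasing $A_i$. With $I(\tau)=\{i:\log A_i\le\tau\}$, the set $b\cap I(\tau)$ is a basis of $I(\tau)$. Therefore
$$\frac nd\sum_{i=1}^d\log A_i-\sum_{i\in b}\log A_i=\int_{-\infty}^{\infty}f(I(\tau))\,d\tau.$$
Some $A_i$ is $O(B)$, by (3). Since $x$ is reduced, every component contains an index with $A_i\gg2^tB$. So on an interval of length $t\log2-O(1)$, the set $I(\tau)$ is nonempty and contains no whole component. By Lemma 3.1, the integrand is at least $1/d$ there and is nonnegative elsewhere. Now (3) and (4) give $\#\mathcal C\ll X^{n/d}2^{-t/d}$.

Summing over the classes proves the proposition. ∎

## 5. Integer values of algebraic functions

**Lemma 5.1.** *Fix $D$ and $0<\theta<1$. Let $P\in\mathbb C[u_1,\dots,u_n,W]$ be nonzero of degree at most $D$, and let $U_i\gg B^\theta$. There is a list of at most $D$ polynomials $A\in\mathbb C[u]$, of degree at most $D$, with the following property. For all but a proportion $O(B^{-\theta^2/3})$ of the integer vectors with $|u_i|\le U_i$, every integer root $|W|\le B$ of $P(u,W)$ equals $A(u)$ for some $A$ in the list. The constant is independent of the coefficients of $P$.*

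*Proof.* We may treat the irreducible factors separately. A factor that does not involve $W$, or that is proportional to $W-A(u)$, is immediate. Assume that $P$ is irreducible and of neither kind.

Let $\Omega$ be the set of $(u,z)\in\mathbb C^{2n}$ for which $P(u+tz,W)$ has a root in $\mathbb C[t]$. Such a root can be taken of degree at most $D$, so $\Omega$ belongs to a fixed constructible family.

We claim that $\Omega$ is not dense. Otherwise, choose $u_0$ so that $P(u_0,W)$ has $\deg_WP$ distinct roots and $(u_0,z)\in\Omega$ for a dense set of $z$. The roots of $P$ expand as power series at $u_0$. One of them restricts to a polynomial of degree at most $D$ on a Zariski dense set of lines through $u_0$. Its homogeneous parts of degree greater than $D$ must vanish. So $P$ has a polynomial root, a contradiction.

Thus $\Omega$ lies in a hypersurface $Q(u,z)=0$ of bounded degree. Choose a bounded nonzero integer vector $z$ with $Q(\cdot,z)\not\equiv0$. Put $U=B^\theta$, and discard the proportion $O(1/U)$ of vectors with $Q(u,z)=0$.

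The remaining vectors are covered by $O(U^{-1}\prod U_i)$ progressions $\{u+tz:|t|\le U\}$ with $Q(u,z)\ne0$. To see this, take a maximal disjoint family of such progressions of half the length, centred at remaining vectors.

On each progression, an irreducible factor of $P(u+tz,W)$ either does not involve $W$ or contains a monomial divisible by $tW$ or $W^2$. The first kind accounts for $O(1)$ values of $t$. For the second, (C) applies with $\Theta\ge UB$. It gives $O(B^{\theta/(1+\theta)+\varepsilon})=O(UB^{-\theta^2/3})$ values. ∎

## 6. The main proposition

Let $F$ be admissible of degree $d$ in $n$ variables. Let $G$ be admissible of degree $e$ in $m$ variables, with linear factors $M_1,\dots,M_e$ normalized as in Section 3. Assume that
$$n/d=m/e,\qquad d\le e.\tag{5}$$
Put $\operatorname{Iso}(F,G)=\{\rho\in\mathrm{GL}_n(\mathbb Q):F=G\circ\rho\}$, taken to be empty if $m\ne n$.

Call $x\in\mathbb Z^n$ *exceptional for $G$* if $F(x)=G(y)\ne0$ for some $y\in\mathbb Z^m$ that is not of the form $\rho x$ with $\rho\in\operatorname{Iso}(F,G)$.

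**Proposition 6.1.** *Let $\eta>0$ be sufficiently small in terms of $F$ and $G$, and let $0<\theta<1$. Let $\mathcal L$ be a family of pairs $(\Lambda,q)$, where $\Lambda\subseteq\mathbb Z^n$ is a lattice and $q\ge B^{n-\eta}$ is an integer. Suppose that:*

1. *$q$ divides $F(x)$ for all $x\in\Lambda$, and $[\mathbb Z^n:\Lambda]\gg q$;*
2. *$\Lambda$ contains $n$ independent vectors of length $O(B^{1-\theta})$;*
3. *each $q$ occurs $O_\varepsilon(B^\varepsilon)$ times, for every $\varepsilon>0$.*

*Then the union of the lattices contains $O(B^{n-\delta})$ vectors $|x|\le B$ that are exceptional for $G$.*

*Proof.* In this proof, $s,V_c,\pi_c,\mathcal O$ and $\kappa$ belong to $G$. Put
$$Y=B^{d/e+\eta},\qquad H=B^{(m+2)\eta},$$
so that $Y^m=B^{n+m\eta}$. Choose $\eta$ so small that
$$Y^{m-\kappa}\le B^{n-\eta},\qquad H^s\le B^{1/2},\qquad H^{C_0}\le Y^{\kappa/2}.$$
The constant $C_0\ge1$ arises in Step 4 and depends only on $n,m,e$.

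Each $\Lambda$ contains $O(B^n/q)=O(B^\eta)$ vectors $|x|\le B$. Also $q\ll B^n$, so $\sum_{\mathcal L}1/q\ll B^\varepsilon$.

**Step 1: discarding atypical solutions.** For each exceptional $x$, fix a reduced witness $y$. This is possible because $\operatorname{Iso}(F,G)$ is stable under composition with $\operatorname{Aut}(G)$.

By Proposition 4.1 and Lemmas 3.2 and 3.4, we may discard $O(B^{n-\delta})$ vectors $x$ and assume three things: $|y|\le Y$, $y\notin\Sigma_G$, and $y$ has the property in Lemma 3.4 for $G$ at scale $Y$.

**Step 2: a lattice for $y$.** If $q\mid G(y)$, define
$$\mathfrak b_j=(q,M_j(y))\subseteq\mathcal O_E,\qquad\Lambda'=\{z\in\mathbb Z^m:M_j(z)\in\mathfrak b_j\text{ for all }j\}.$$
Then $y\in\Lambda'$, $\mathcal O\Lambda'\subseteq\Lambda'$, and $q$ divides $\prod\mathfrak b_j$. For each $q$ there are $O(B^\varepsilon)$ possible lattices $\Lambda'$.

Call $q$ *bad* if some such $\Lambda'$, arising from $|y|\le Y$ with $G(y)\ne0$, contains a vector $z$ with $0<|z|\le Y/H$. We count the bad $q$.

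The set $J=\{j:M_j(z)=0\}$ is Galois-stable. The common kernel of the $M_j$ with $j\in J$ is a rational subspace of some dimension $r\ge1$. Given $J$, there are $O((Y/H)^r)$ choices for $z$ and $O(Y^{m-r})$ choices for $(M_j(y))_{j\in J}$.

The ideal $\mathfrak b_j$ divides the nonzero number $M_j(y)$ if $j\in J$, and the nonzero number $M_j(z)$ otherwise. So these choices leave $O(B^\varepsilon)$ possibilities for the $\mathfrak b_j$, and hence for $q$.

There are therefore $O(B^\varepsilon Y^m/H)=O(B^{n-2\eta+\varepsilon})$ bad $q$. Their lattices contain $O(B^{n-\eta+\varepsilon})$ vectors $|x|\le B$, and we discard these.

Now fix $(\Lambda,q)$ with $q$ not bad, and fix one $\Lambda'$. It suffices to show that the number of remaining pairs $(x,y)$ belonging to these lattices is
$$O(B^{n-\theta^2/3}/q).\tag{6}$$

**Step 3: small coordinates.** Let $g,g'$ be matrices whose columns are reduced bases of $\Lambda,\Lambda'$. Write $x=gu$ and $y=g'v$, and let $\mathcal P$ be the resulting set of integer points $(u,v)$. Its projection to $u$ is injective. We have $|u_i|\le U_i$, where $U_i\asymp B/|g_i|$ and
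$$B^\theta\ll U_i\ll H,\qquad\prod U_i\ll B^n/q,\qquad|v_j|\ll Y/|g'_j|\le H.$$

Let $\mathcal I$ be the space of complex forms in $y$ that are multilinear in the projections $y_1,\dots,y_s$. For $s=1$ these are just the linear forms. We claim that $\mathcal I$ has a basis of rational forms $w$ whose values at our points $y$ are integers of size $O(H^s)$.

Let $\ell(y)=\sum a_jv_j$ with $a_j\in\{0,\dots,s\}$, and put $w_\ell(y)=\prod_c\ell(y_c)$. These forms are rational. They span $\mathcal I$, because $w_\ell$ is a polynomial of degree $s$ in the $a_j$, and the $w_\ell$ for all complex $\ell$ span $\mathcal I$.

There is a positive integer $D_0$, depending only on $G$, such that each $D_0\pi_c$ is an $\mathcal O_E$-linear combination of elements of $\mathcal O$. Since $\mathcal O$ preserves $\Lambda'$, we have $D_0\ell(y_c)\in\mathcal O_E$. Also $|\ell(y_c)|\ll H$. So we may choose the basis among the forms $D_0^sw_\ell$.

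**Step 4: each $w(y)$ is algebraic in $u$.** Let $\mathcal S$ be the space of rational polynomials in $(u,v)$ of degree at most $e$ that vanish on $\mathcal P$. It contains $F(gu)-G(g'v)$. It is defined by linear equations with integer coefficients $O(H^e)$ in a bounded number of unknowns. By Cramer's rule, it has an integer basis with coefficients bounded by a fixed power of $H$.

Fix $(u,v)\in\mathcal P$, and consider the space of $b\in\mathbb C^m$ satisfying
$$\nabla_vQ(u,v)\cdot b=0\quad\text{for all }Q\in\mathcal S.\tag{7}$$
By Cramer's rule again, this space is spanned by integer vectors $b$ of size $O(H^{C_0})$. Take one of them and put $z=g'b$.

If $|g'_j|$ exceeds a suitable constant times $Y$, then $v_j$ vanishes on $\mathcal P$. In that case $v_j\in\mathcal S$, so $b_j=0$. Hence $|z|\ll YH^{C_0}$, and $|z|\le Y^{1+\kappa}$ for large $B$.

Applying (7) to $F(gu)-G(g'v)$ gives $\nabla G(y)\cdot z=0$. By Step 1, $z=\sum\lambda_cy_c$ with $\sum\lambda_c=0$. Multilinearity gives $\nabla w(y)\cdot z=(\sum\lambda_c)w(y)=0$. So at every point of $\mathcal P$,
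$$\text{every }b\text{ satisfying (7) also satisfies }\nabla w(g'v)\cdot g'b=0.\tag{8}$$

Fix a basis form $w$. Let $Z\subseteq\mathbb C^{n+m}$ be the set of common zeros of $\mathcal S$ at which (8) holds. It contains $\mathcal P$ and belongs to a fixed constructible family.

For fixed $u$, partition the fibre of $Z$ into finitely many smooth connected locally closed varieties. Their tangent vectors satisfy (7), so $w(g'v)$ is constant on each. Thus the image of $Z$ under $(u,v)\mapsto(u,w(g'v))$ has finite fibres over $u$, and is not dense in $\mathbb C^{n+1}$.

We obtain a nonzero polynomial $P_w$, of degree at most a bounded number $D$, such that $P_w(u,w(y))=0$ on $\mathcal P$.

**Step 5: each $w(y)$ is polynomial in $x$.** Apply Lemma 5.1 to every $P_w$. After removing a set of size (6), we can divide $\mathcal P$ into $O(1)$ pieces on each of which
$$w(y)=A_w(x)$$
for every basis form $w$. The $A_w$ are polynomials of degree at most $D$ that depend on the piece.

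If the vectors $x$ of a piece lie on a hypersurface of degree at most $2eD$, the piece has $O(B^{-\theta}\prod U_i)$ points. This is within (6). It remains to show that no other piece exists.

Suppose that one does. Every polynomial relation of degree at most $2eD$ among its vectors $x$ then holds identically. In particular, each $A_w$ equals all its conjugates, so it has rational coefficients.

**Step 6: linearity.** The numbers $w(y)$ are coordinates of the tensor $y_1\otimes\dots\otimes y_s$. So the $A_w$ define a nonzero polynomial map $A:\mathbb C^n\to V_1\otimes\dots\otimes V_s$. It satisfies the quadratic equations defining pure tensors. By Gauss's lemma,
$$A(x)=\psi(x)\,\varphi_1(x)\otimes\dots\otimes\varphi_s(x),$$
where $\psi$ is a polynomial and each $\varphi_c:\mathbb C^n\to V_c$ is a polynomial map with coprime coordinates. These factors are unique up to constants. Put $\varphi=\sum\varphi_c$.

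Grouping the factors of $G$, one from each component, writes $G$ as a form of degree $e/s$ in the $w$. The equation $F(x)=G(y)$ on the piece therefore gives the identity
$$F=\psi^{e/s}\cdot(G\circ\varphi).$$
Since $F$ is squarefree and $e/s\ge2$, the polynomial $\psi$ is constant. Normalize it to 1.

Each $M_j\circ\varphi$ divides $F$, so it is homogeneous. If their degrees differed within a circuit, a proper subsum of the circuit relation would vanish identically on $\varphi$. On the piece, $y_c$ is a multiple of $\varphi_c(x)$, so this would put $y$ in $\Sigma_G$. That is excluded by Step 1. Hence every $\varphi_c$ is homogeneous.

The $A_w$ are rational, so conjugation permutes the $\varphi_c$ up to constants. The action is transitive by Lemma 3.1, so all the $\varphi_c$ have the same degree. Thus $d=e\deg\varphi$. By (5), $\varphi$ is linear, $d=e$ and $m=n$.

Take a pair $(x,y)$ in the piece. Then $y_c=t_c\varphi_c(x)\ne0$ with $\prod t_c=1$. The map $\rho=\sum t_c\varphi_c$ is the unique linear map such that $\rho x=y$ and $w\circ\rho=A_w$ for all $w$. These conditions are defined over $\mathbb Q$, so $\rho$ is rational. Also $G\circ\rho=F$, and $\rho$ is invertible because $F$ has rank $n$.

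So $y=\rho x$ with $\rho\in\operatorname{Iso}(F,G)$. This contradicts the choice of $y$, and (6) follows. ∎

## 7. Many vectors are not exceptional

**Proposition 7.1.** *Assume (5). There is $c_0>0$, depending only on $F$ and $G$, with the following property. For every $N$ and all sufficiently large $B$, each residue class modulo $N$ contains at least $c_0(B/N)^n$ vectors $|x|\le B$ with $F(x)\ne0$ that are exceptional for neither $F$ nor $G$.*

*Proof.* Take $\eta$ small enough for both pairs $(F,F)$ and $(F,G)$. Put
$$B_1=B^{1-\eta/(2n)},\qquad\zeta=\frac{\eta}{4n^2},\qquad\xi=\frac{\zeta}{2n}.$$
Let the $F_l$ be the irreducible factors of $F$ over $\mathbb Q$. Choose a factor $L_{i(l)}$ of each, and put $Q_l=B_1^{n\deg F_l/d}$.

Choose distinct primes $p_l\in(Q_l^{1-\xi},Q_l]$ that split completely in $E$. Using a fixed prime $\mathfrak p_l$ above each $p_l$, set
$$q=\prod p_l,\qquad\Lambda=\{x\in\mathbb Z^n:L_{i(l)}(x)\in\mathfrak p_l\text{ for all }l\}.$$
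For large $B$, the lattice has index $q$, and $q$ divides $F$ on it. Also $B^{n-\eta}\le B_1^{n(1-\xi)}\le q\le B_1^n$. By the prime ideal theorem, the sum of $1/q$ over these choices tends to a positive constant.

We remove the choices for which $\Lambda$ contains a vector $0<|z|\le B_1^{1-\zeta}$. Let $F_0$ be the product of the $F_l$ that vanish at $z$. Then $z$ lies in the common kernel of the linear factors of $F_0$. This is a rational subspace of dimension $r\ge1$, and $n\deg F_0/d\le n-r$ by (1).

Given $F_0$, there are $O(B_1^{(1-\zeta)r})$ choices for $z$. The primes belonging to $F_0$ have at most $B_1^{n-r}$ choices. Every other $p_l$ divides a nonzero integer of size $B^{O(1)}$ determined by $z$, so it has $O(1)$ choices. We thus remove $O(B_1^{n-\zeta})$ choices, which changes $\sum1/q$ by $O(B_1^{-\zeta/2})$.

By Minkowski's second theorem, every remaining lattice has largest successive minimum
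$$\ll B_1^{1+(n-1)\zeta}\le B^{1-\eta/(4n)}.$$
So Proposition 6.1 applies with $\theta=\eta/(4n)$.

For large $B$, every $q$ is coprime to $N$. Each lattice then contains $\gg(B/N)^n/q$ vectors $|x|\le B$ in the given class with $F(x)\ne0$. Each such vector lies in $O(1)$ of the lattices, because $F(x)$ has $O(1)$ prime factors of the relevant sizes. These constants are independent of $N$. So the union contains $\gg(B/N)^n$ such vectors, of which only $O(B^{n-\delta})$ are exceptional. ∎

**Proposition 7.2.** *Under either hypothesis of Theorem 3, only $o(B^n)$ vectors $|x|\le B$ are exceptional for $F$.*

*Proof.* **(i)** Let $\ell_1,\dots,\ell_n$ be independent primitive integer linear forms dividing $F$. Fix $\eta$ as in Proposition 6.1, and let $0<\theta<\eta/(2n)$.

Consider the vectors $|x|\le B$ for which every $|\ell_i(x)|$ is at least $B^{1-\eta/(2n)}$ and has a prime factor $p_i\in(B^\theta,B^{\eta/(2n)}]$. By the upper-bound sieve, this omits a proportion $O(\theta/\eta)+o(1)$ of the vectors, with an implied constant independent of $\theta$.

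For such $x$, put
$$a_i=|\ell_i(x)|/p_i,\qquad q=\prod a_i,\qquad\Lambda=\{z\in\mathbb Z^n:a_i\mid\ell_i(z)\text{ for all }i\}.$$
Then $x\in\Lambda$, $q\ge B^{n-\eta}$, the index of $\Lambda$ is $\asymp q$, and $q$ divides $F$ on $\Lambda$. The lattice contains $n$ independent vectors of length $O(\max a_i)=O(B^{1-\theta})$. Each $q$ has $O(B^\varepsilon)$ factorizations $(a_i)$. Apply Proposition 6.1, and then let $\theta\to0$.

**(ii)** By Proposition 4.1 and Lemma 3.2, we need only consider solutions of $F(x)=F(y)\ne0$ with $|y|\le Y=B^{1+\eta}$, where $\eta>0$ is small.

Let $Z$ be an irreducible subvariety of $F(x)=F(y)$, of dimension $r>n$ and degree $D$, on which $F(x)\not\equiv0$. Fixing $x$ and cutting with hyperplanes gives an irreducible curve of degree at most $D$ on which $F(y)$ is a nonzero constant.

At a place at infinity of this curve, at least $d-n+1$ of the $L_i(y)$ have a pole, by general position. Each of the others has a zero of order at most $D$. The orders add up to zero, so $(n-1)D\ge d-n+1$. Hence $D\ge d/n\ge(2n)^{4n}$.

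Apply the second part of (D) repeatedly to components of dimension greater than $n$. If a component is not defined over $\mathbb Q$, intersect it with a distinct conjugate instead. Since
$$\sum_{r=n+1}^{2n-1}\frac r{4n^2}<\frac38,$$
our solutions lie on $O(Y^{3/8})$ varieties over $\mathbb Q$ of bounded degree and dimension at most $n$.

By Pila's bound, each accounts for $O(Y^{n-1/2+\varepsilon})$ vectors $x$, unless it is an affine subspace that projects onto the $x$-space. Such a subspace is a graph $y=\rho x+b$ over $\mathbb Q$, with $F(\rho x+b)=F(x)$. Every $L_i(\rho x+b)$ is then a homogeneous linear factor of $F$. So $b=0$ and $\rho\in\operatorname{Aut}(F)$.

There are therefore $O(Y^{n-1/8+\varepsilon})=o(B^n)$ remaining exceptional vectors. ∎

## 8. Proofs of the theorems

**Proposition 8.1.** *Assume (5), and let $x^0\in\mathbb Z^n$ be nonzero. There are $\gg X^{n/d}$ distinct integers $0<|h|\le X$ of the form $h=F(x)$, where $x$ is exceptional for neither $F$ nor $G$, and*
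$$\rho x\in\mathbb Z^m\iff\rho x^0\in\mathbb Z^m\qquad\text{for all }\rho\in\operatorname{Iso}(F,G).$$

*Proof.* If $\operatorname{Aut}(F)$ is finite, this follows from Proposition 7.1 by taking $N$ to be a common denominator for $\operatorname{Iso}(F,G)$. The general case needs a short sieve.

By (2), the set $\operatorname{Iso}(F,G)\cup\operatorname{Aut}(F)$ is a finite union of cosets $\rho_iT$. For $x\ne0$, define lattices in $k$ by
$$\mathfrak a_i(x)=\{\lambda\in k:\rho_i\lambda x\in\mathbb Z^n\}.$$
We shall arrange that $\mathfrak a_i(x)=\mathfrak a_i(x^0)$ for all $i$. Choose a large number $p_0$.

At a prime $p\le p_0$, the localizations agree if $x$ is $p$-adically close enough to $x^0$. So it suffices there to impose $x\equiv x^0\pmod N$, for a suitable $N$ composed of primes at most $p_0$.

At a prime $p>p_0$, the matrices $\rho_i^{\pm1}$ and $\pi_c$ are integral. Suppose that no $x_c$ vanishes modulo a prime above $p$. Then $\rho_i\lambda x$ is $p$-integral exactly when all the $\lambda_c$ are, and this condition does not involve $x$. For large $p_0$, the vector $x^0$ has this nonvanishing property at every $p>p_0$.

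If $x$ lacks the property at $p$, then two distinct factors $L_j(x),L_{j'}(x)$ vanish modulo a prime above $p$. This confines $x$ to $O(p^{n-2})$ classes modulo $p$. The primes $p_0<p\le B^{1/2}$ therefore exclude $O((B/N)^n/p_0)$ vectors $|x|\le B$ in our class. Larger primes exclude $O(B^{n-1/2+\varepsilon})$ vectors, by Lemma 3.3.

The constant $c_0$ in Proposition 7.1 is independent of $N$. So for large $p_0$ we retain $\gg B^n$ non-exceptional vectors with $F(x)\ne0$ and $\mathfrak a_i(x)=\mathfrak a_i(x^0)$ for all $i$. For a small constant $\beta>0$, we still retain $\gg B^n$ after requiring $|x_c|\ge\beta B$ for all $c$.

If two retained vectors $x,x'$ have the same value, then $x'=\rho_i\lambda x$ with $\lambda\in\mathfrak a_i(x^0)$ and all $|\lambda_c|\ll1/\beta$. There are $O(1)$ such $\lambda$. So the retained vectors give $\gg B^n$ distinct values. Take $B$ to be a small multiple of $X^{1/d}$. ∎

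**Proof of Theorem 2.** Combine Proposition 4.1 with Proposition 8.1 for $G=F$. ∎

**Proof of Theorem 1.** The implications (c)⇒(a)⇒(b) are immediate. Assume (b), and let $e=\deg G$. Then $R_F\sim R_G$, so $n/d=m/e$ by Theorem 2. Conditions (b) and (c) are symmetric in $F$ and $G$, so we may assume $d\le e$.

Suppose that some nonzero $x^0\in\mathbb Z^n$ has no integral image under $\operatorname{Iso}(F,G)$. Proposition 8.1 then gives $\gg X^{n/d}$ values of $F$ that are not values of $G$. This contradicts (b).

In particular $\operatorname{Iso}(F,G)$ is nonempty. So $m=n$, $e=d$, and $G=F\circ\rho$ for some $\rho\in\mathrm{GL}_n(\mathbb Q)$. Since $\operatorname{Iso}(F,G)=\rho^{-1}\operatorname{Aut}(F)$, we have shown that $\mathbb Z^n\subseteq\bigcup_\gamma\gamma\rho\mathbb Z^n$.

As $d=e$, we may exchange $F$ and $G$. This gives $\rho\mathbb Z^n\subseteq\bigcup_\gamma\gamma\mathbb Z^n$. The two inclusions imply (c). ∎

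**Proof of Theorem 3.** In case (i), a rational factor lies in a Galois-fixed component. In case (ii), any $n+1$ factors form a circuit. In both cases $s=1$. So $\operatorname{Aut}(F)$ is finite by (2), and every representation of a nonzero value is reduced.

Choose an $\operatorname{Aut}(F)$-invariant Euclidean norm. For fixed $H$, let
$$\mathcal D_H=\{x\in\mathbb R^n:|F(x)|\le1,\ \|x\|\le H\}.$$
By Proposition 7.2, all but $o(X^{n/d})$ integer points $x\in X^{1/d}\mathcal D_H$ have $F(x)\ne0$, are not exceptional, and are fixed by no nontrivial automorphism. The value at such a point has exactly $\nu(x)$ representations, all in the same region. So the number of values taken in the region is
$$\sum_{x\in\mathbb Z^n\cap X^{1/d}\mathcal D_H}\frac1{\nu(x)}+o(X^{n/d})=\big(\omega_F\operatorname{vol}\mathcal D_H+o(1)\big)X^{n/d}.$$
Proposition 4.1 bounds the number of other values by $O(X^{n/d}(H^{-\delta}+X^{-\delta}))$. Let $X\to\infty$ and then $H\to\infty$. The limiting volume is finite because $R_F(X)\ll X^{n/d}$. The same estimates show that almost all values have essentially one representation. ∎

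**Proof of Corollary 4.** The class of $F\circ\rho$ is determined by the lattice $\Lambda=\rho\mathbb Z^n$. By (c), $\Lambda\subseteq N^{-1}\mathbb Z^n$, where $N$ is a common denominator for $\operatorname{Aut}(F)$. The lattices $\gamma\Lambda$ cover $\mathbb Z^n$, so $\Lambda$ has covolume at most $\#\operatorname{Aut}(F)$. This leaves finitely many $\Lambda$. If $\operatorname{Aut}(F)\subseteq\{\pm1\}$, then (c) says that $\Lambda=\mathbb Z^n$. ∎

**Proof of Corollary 5.** Let $L,L'$ be linear forms whose coefficients are bases of $M,M'$. Let $F,G$ be their norms, multiplied by a common integer to clear denominators. Both forms are irreducible and have full rank, and $F$ is admissible.

Lemma 3.2 gives $R_G(X)\gg X^{m/e-\varepsilon}$. So $m/e\le n/d<1$, and $G$ is admissible too. Theorem 1 gives $G=F\circ\rho$.

Comparing linear factors gives $L'=\lambda\,\sigma(L)\circ\rho$ for an embedding $\sigma$ of $K$. Taking ratios of values shows that $\sigma(K)=K'$. Then $\lambda\in K'$, and taking norms gives $N(\lambda)=1$.

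Under the last hypothesis, $K$ has no nontrivial automorphism. The same comparison then shows that every element of $\operatorname{Aut}(F)$ acts as multiplication by some $\lambda_0\in K$ of norm 1 preserving $\mathbb QM$. Since $\mathbb QM\ne K$, we have $\mathbb Q(\lambda_0)\ne K$. So $\lambda_0=\pm1$, and (c) gives $\rho\mathbb Z^n=\mathbb Z^n$. ∎

**Example: infinitely many classes with one value set.** Let $\tau=(1+\sqrt5)/2$, $\alpha=x_1+\tau x_2$ and $\beta=x_3+\tau x_4$. The form
$$F=N_{\mathbb Q(\sqrt5)/\mathbb Q}(\alpha^4-2\beta^4)$$
is an incomplete norm form of degree 8. It is invariant under $(\alpha,\beta)\mapsto(\tau\alpha,\tau\beta)$.

The prime 3 is inert, and the group $(\mathbb Z[\tau]/3^j)^\times/(\mathbb Z/3^j)^\times$ has order $4\cdot3^{j-1}$. It is generated by $\tau$, since $\tau^2=1+\tau$ and $\tau^4=2+3\tau$. So some power of $\tau$ moves any given $\alpha$ into $\mathbb Z+3^j\tau\mathbb Z$.

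All the forms $F(x_1,3^jx_2,x_3,x_4)$ with $j\ge0$ therefore have the same value set. They are pairwise inequivalent over $\mathbb Z$, because (2) implies that every automorphism of $F$ has determinant $\pm1$. Thus the bound of two classes in [FK] has no analogue in four variables.

## References

- [BHB] T. D. Browning and D. R. Heath-Brown, *Plane curves in boxes and equal sums of two powers*, Math. Z. 251 (2005).
- [CK] J. E. Cremona and P. Koymans, *Lattice coverings and homogeneous covering congruences*, arXiv:2601.03212.
- [Ed] J. Edmonds, *Lehman's switching game and a theorem of Tutte and Nash-Williams*, J. Res. Nat. Bur. Standards 69B (1965).
- [EM] P. Erdős and K. Mahler, *On the number of integers which can be represented by a binary form*, J. London Math. Soc. 13 (1938).
- [Ev] J.-H. Evertse, *On sums of S-units and linear recurrences*, Compositio Math. 53 (1984).
- [FK] É. Fouvry and P. Koymans, *Binary forms with the same value set I, II, III*, arXiv:2404.11231, 2404.13952, 2404.18725.
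- [FW] É. Fouvry and M. Waldschmidt, *Number of integers represented by families of binary forms*, arXiv:2206.03733.
- [HB1] D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. 155 (2002).
- [HB2] D. R. Heath-Brown, *Counting rational points on algebraic varieties*, in Lecture Notes in Math. 1891 (2006).
- [Ma] O. Marmon, *A generalization of the Bombieri–Pila determinant method*, arXiv:0905.4443.
- [Pe] R. Perlis, *On the equation $\zeta_K(s)=\zeta_{K'}(s)$*, J. Number Theory 9 (1977).
- [Pi] J. Pila, *Density of integral and rational points on varieties*, Astérisque 228 (1995).
- [Sc] W. M. Schmidt, *Norm form equations*, Ann. of Math. 96 (1972).
- [St] C. L. Stewart, *On the number of solutions of decomposable form inequalities*, arXiv:2410.01097.
- [SW] P. Salberger and T. D. Wooley, *Rational points on complete intersections of higher degree, and mean values of Weyl sums*, J. London Math. Soc. 82 (2010).
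- [SX] C. L. Stewart and S. Y. Xiao, *On the representation of integers by binary forms*, Math. Ann. 375 (2019).
- [Th] J. L. Thunder, *Decomposable form inequalities*, Ann. of Math. 153 (2001).
- [Xi] S. Y. Xiao, *Square-free values of decomposable forms*, arXiv:1612.08028.
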